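\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{clm}[pro]{Claim}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title{Distance and singular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bachman and Schleimer, extending a theorem of Hartshorn, bounded the distance of a knot in bridge position linearly in the Euler characteristic of any embedded essential surface in its complement. We remove the hypothesis that the surface is embedded. There is a universal constant $C$ such that every $\pi_1$-injective proper map of a surface $S$ with $\chi(S)<0$ forces the distance to be at most $C|\chi(S)|$. The same holds for Heegaard splittings of closed manifolds. The proof also bounds distance by a universal multiple of hyperbolic volume.
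\end{abstract}
\maketitle

\noindent Keywords: Heegaard Splitting, Curve Complex, Surface Subgroup

\section{Introduction.}

A Heegaard splitting of large {\it distance}, in the sense of Hempel \cite{He}, excludes simple surfaces from a 3-manifold. Hartshorn \cite{Ha} showed that an embedded incompressible surface has genus at least half the distance. Bachman and Schleimer defined a distance $d(K,F)$ for a knot $K\subset M$ with bridge surface $F$, and proved the corresponding result for the knot exterior $M_K$.

\medskip
\noindent {\bf Theorem} \cite{BS}. {\it If $S\subset M_K$ is properly embedded, orientable and essential, then $d(K,F)\le 2-\chi(S)$.}
\medskip

This bound has since been refined. Tomova \cite{To} and Jang \cite{Ja} treat meridional surfaces. For other boundary slopes, Blair, Campisi, Johnson, Taylor and Tomova \cite{BCJTT} bound the product of $d(K,F)-2$ and the bridge number. All of these results need $S$ to be embedded, because their proofs use the level curves of $S$ as a path in the curve or arc complex.

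Embedded surfaces can be scarce. Li \cite{Li} constructs non-Haken manifolds with splittings of arbitrarily large distance. On the other hand, every hyperbolic 3-manifold of finite volume contains immersed $\pi_1$-injective closed surfaces of genus at least two \cite{CLR,KM}. Our main result shows that singular surfaces also bound distance linearly. We allow $K$ to be empty, in which case $d(K,F)$ is Hempel's distance.

\medskip
\noindent {\bf Theorem \ref{t:main}.} {\it There is a universal constant $C$ with the following property. Let $K$ be a knot, or the empty set, in bridge position with respect to a Heegaard surface $F$ of a closed, orientable 3-manifold $M$. Let $S$ be a compact, connected surface with $\chi(S)<0$, and let $f\colon (S,\partial S)\to (M_K,\partial M_K)$ be any $\pi_1$-injective map. Then $d(K,F)\le C|\chi(S)|$.}
\medskip

The constant is independent of $M$, of the genus of $F$, of the bridge number, and of the self-intersections of $f$. It is large and we do not compute it, so for embedded surfaces the earlier bounds remain numerically better. The linear rate cannot be improved. The 2-bridge knot with continued fraction $[4,\dots,4]$ of length $2g$ has genus $g$, and a comparison with the Farey graph shows that its distance is at least $g$.

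The level curves of a singular surface are not simple, so we do not use them. Instead, hyperbolic geometry lets us replace the surface by an embedded 2-complex whose size is linear in $|\chi(S)|$. Call a complex {\it removable} if it can be homotoped off a spine of the punctured surface $F-K$. Most of the paper is devoted to the following theorem.

\medskip
\noindent {\bf Theorem \ref{t:complex}.} {\it If $M_K$ contains a 2-complex with $N$ simplices which is not removable, then $d(K,F)\le C_0N$, where $C_0$ is a universal constant.}
\medskip

The idea is as follows. Each level surface meets the complex in a graph which carries essential loops. We follow such a graph upward until none of its essential loops survives. If this takes the loss of $k$ edges, then some essential loop crosses the graph at most $2k$ times, and we have moved a distance at most linear in $k$. The difficulty is that the 1-skeleton may have far more than $N$ critical points. We use thin position to confine the excess to $I$-bundles, and then discard most of each bundle by a homotopy.

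Several ingredients are borrowed. We work between a level near one disk set and a level near the other, as in \cite{BS}. Thin position is due to Gabai \cite{Ga}, and its use for a 1-skeleton to Thompson \cite{Tho}. The count of non-parallel pieces is that of Kneser and Haken. Lackenby and Purcell \cite{LP} obtain linear bounds for fibered manifolds, with constants depending on the genus, by crossing parallelity bundles in a single step. Our treatment of $I$-bundles is similar in spirit.

The last section contains applications, including the following two.

\medskip
\noindent {\bf Corollary \ref{c:free}.} {\it If $d(K,F)\ge 2Cr$, then every subgroup of $\pi_1(M_K)$ of infinite index and rank at most $r$ is a free product of abelian groups. If $K$ is empty, every such subgroup is free.}

\medskip
\noindent {\bf Corollary \ref{c:volume}.} {\it If $d(K,F)\ge 3$, then $d(K,F)\le C_1\vol(M_K)$, where $C_1$ is a universal constant.}
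\medskip

For closed manifolds of sufficiently large distance, Hamenst\"adt and J\"ackel \cite[Theorem 5]{HJ} prove the second of these with a constant depending on the genus of $F$. Related results on $\pi_1(M)$, for gluings by high powers of a fixed pseudo-Anosov map, are due to Namazi and Souto \cite{NS}.

We do not know whether anything need be lost in passing to singular surfaces.

\medskip
\noindent {\bf Question.} {\it Under the hypotheses of Theorem \ref{t:main}, with $S$ orientable, is $d(K,F)\le 2-\chi(S)$?}

\section{Basic Definitions.}

Throughout, $M$ is a closed, connected, orientable 3-manifold with Heegaard surface $F$, and $K$ is either empty or a knot meeting each handlebody in a trivial tangle. We write $M_K$ for the exterior of $K$ and identify its interior with $M-K$. Set $F_K=F-K$. As in \cite{BS}, distance is considered only when $\chi(F_K)\le -2$. Hence $\pi_1(F_K)$ cannot be generated by two elements. Note that it surjects onto $\pi_1(M_K)$.

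The symbol $O(x)$ denotes a quantity bounded by a universal constant times $x$.

Fix a height function $h\colon M\to[0,1]$ as in \cite[Section 5]{BS}. Thus $h^{-1}(0)$ and $h^{-1}(1)$ are spines of the two handlebodies, and their complement is a product $F\times(0,1)$ in which $K$ is vertical. Put
\[F(t)=h^{-1}(t)-K,\quad H(t)=h^{-1}[0,t]-K,\quad H'(t)=h^{-1}[t,1]-K.\]
We identify each $F(t)$ with $F_K$ using the product structure.

\begin{dfn}
A {\it spine} of $F_K$ is a graph $P\subset F_K$ such that $F-P$ consists of one open disk around each point of $K\cap F$, or of a single disk if $K$ is empty. A polyhedron $Z\subset M-K$ is {\it removable} if its inclusion is homotopic in $M-K$ to a map whose image misses some spine of $F_K$.
\end{dfn}

\section{The Arc Complex}

The vertices of the {\it arc complex} are the isotopy classes of essential arcs and essential (that is, nontrivial and non-peripheral) simple loops in $F_K$. Disjoint classes are joined by an edge of length one. Let $V$ and $V'$ be the sets of vertices bounding compressions below and above $F$, in the sense of \cite{BS}. Then $d(K,F)=\dist(V,V')$. All we use about $V$ and $V'$ is that they contain the boundaries of compressing disks.

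We need two known facts. First, if $d(K,F)\ge3$, then $M-K$ is hyperbolic of finite volume. This is \cite[Corollary 6.2]{BS} when $K$ is a knot, and follows from \cite{He} and Perelman's geometrization theorem when $K$ is empty. Second, the standard surgery argument (see \cite{He}) shows that essential simple loops with intersection number $i$ are at distance at most $2i+1$.

A connected graph $\sigma\subset F_K$ is of exactly one of the following kinds.
\begin{enumerate}
\item It lies in a disk with at most one puncture. Its image in $\pi_1(F_K)$ is then trivial or generated by a peripheral loop. We call $\sigma$ {\it inessential}.
\item Each complementary region is a disk with at most one puncture. Its image is then all of $\pi_1(F_K)$. We say $\sigma$ {\it fills}.
\item Its regular neighborhood $N(\sigma)$ has an essential boundary component. Its image then has infinite index.
\end{enumerate}
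A general graph is {\it inessential} if all its components are, and {\it essential} otherwise. It {\it fills} if some component does. A graph whose components have rank at most two never fills.

\begin{dfn}
For a graph $\tau\subset F_K$, let $\CC(\tau)$ be the set of essential simple loops which are homotopic to a closed path in $\tau$ running over each edge at most twice. Let $\nu(\tau)$ be the least number of open edges whose deletion leaves a graph that does not fill.
\end{dfn}

Neither is changed by subdividing edges, and $\CC(\sigma)\subset\CC(\tau)$ for every subgraph $\sigma\subset\tau$. Two graphs are {\it parallel} if some isomorphism between them is homotopic in $F_K$ to the inclusion. Parallel graphs have the same set $\CC$.

\section{Lemmas}

\begin{lem}\label{l:diam}
If $\tau$ is essential, then $\CC(\tau)$ is non-empty and has diameter at most $16\nu(\tau)+2$.
\end{lem}

\begin{proof}
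Delete $k=\nu(\tau)$ edges so that the remainder does not fill. If the remainder is inessential, restore edges one at a time until it first becomes essential. The image in $\pi_1(F_K)$ of the new component is generated by two elements, so it does not fill. In either case we obtain an essential subgraph $\sigma$ which does not fill, contains all vertices, and omits at most $k$ edges.

Let $\alpha$ be an essential component of $\partial N(\sigma)$. Then $\alpha\in\CC(\tau)$, and $\alpha$ crosses $\tau$ at most $2k$ times. So $\alpha$ has intersection number at most $4k$ with each element of $\CC(\tau)$.
\end{proof}

\begin{lem}\label{l:saddle}
If $\tau$ is essential and $\tau'$ is obtained from it by a saddle move away from the vertices, then $\CC(\tau)\cup\CC(\tau')$ has diameter $O(\nu(\tau)+1)$.
\end{lem}

\begin{proof}
Let $\tau_0$ be the intermediate graph, which has a vertex of valence four at the saddle. Then $\CC(\tau)\cup\CC(\tau')\subset\CC(\tau_0)$. Deleting the edges at that vertex shows $\nu(\tau_0)\le\nu(\tau)+4$. Apply Lemma \ref{l:diam}.
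\end{proof}

\begin{lem}\label{l:chain}
Let $\CC_0,\dots,\CC_m$ be non-empty subsets of a metric space, and let $A,w_1,\dots,w_m\ge0$. Suppose that
\begin{enumerate}
\item if $i<l$ and $\CC_i\cap\CC_l=\emptyset$, then $\diam\CC_j\le A(w_{i+1}+\dots+w_l)$ for all $i\le j\le l$, and
\item $\dist(\CC_{j-1},\CC_j)\le Aw_j$ for all $j$.
\end{enumerate}
Then $\dist(\CC_0,\CC_m)\le4A\sum w_j$.
\end{lem}

\begin{proof}
Start with $i=0$. Let $l>i$ be the least index with $\CC_i\cap\CC_l=\emptyset$, and put $W=w_{i+1}+\dots+w_l$. The sets $\CC_i$, $\CC_{l-1}$, $\CC_l$ have diameter at most $AW$. The first two intersect, and the last two are within $AW$ of each other. So $\diam(\CC_i\cup\CC_l)\le4AW$. Replace $i$ by $l$ and repeat. When no $l$ exists, $\CC_i$ meets $\CC_m$. Now add the estimates.
\end{proof}

\begin{lem}\label{l:freeproduct}
If $P$ is a spine of $F_K$, then $\Lambda_P=\pi_1(M-K-P)$ is the free product of a free group and, when $K\ne\emptyset$, the peripheral subgroup $\ZZ^2$ of $K$.
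\end{lem}

\begin{proof}
The exterior of $P$ in $M$ consists of the two handlebodies glued along the disks of $F-N(P)$. If $K$ is empty, it is a handlebody. Otherwise we may take these disks to be small. The frontiers of neighborhoods of a system of bridge disks then cut the exterior of $P$ into two handlebodies and a solid torus with core $K$. Apply van Kampen's theorem.
\end{proof}

Fix $\epsilon>0$ with $4\epsilon$ less than the Margulis constant. In an orientable hyperbolic 3-manifold of finite volume, let $X$ be the set of points with injectivity radius at least $\epsilon$. The closures of its complementary components are tubes and cusps, which we call {\it thin pieces}. The next lemma is a local form of a theorem of J{\o}rgensen and Thurston. The construction follows Kobayashi and Rieck \cite{KR}.

\begin{lem}\label{l:mesh}
There is a triangulation of $X$ such that each ball of radius $\epsilon$ centered in $X$ meets $O(1)$ tetrahedra.
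\end{lem}

\begin{proof}
The lifts of the thin pieces are bounded by ellipsoids in the Klein model. By the Margulis lemma they are at least $2\epsilon$ apart. Take a maximal $(\epsilon/100)$-separated subset of the $(\epsilon/2)$-neighborhood of $X$, and perturb it so that its Voronoi decomposition is transverse to $\partial X$. The cells meeting $X$ are small embedded convex polyhedra. By volume comparison each has $O(1)$ faces, and $O(1)$ of them meet any of the given balls.

Each face meets $X$ in a convex polygon with at most one open ellipse removed. Divide this set into $O(1)$ disks with $O(1)$ sides. Suppose a cell $Q$ meets both $X$ and a thin piece. By convexity, the rays from a point interior to $Q$ and to the thin piece exhibit $Q\cap X$ as a product $(\partial Q\cap X)\times I$, with the fibers over $\partial Q\cap\partial X$ collapsed. So the cell structure on $\partial Q\cap X$ extends over $Q\cap X$ with $O(1)$ cells. Subdividing gives the triangulation.
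\end{proof}

\section{Proof of the Theorem on Complexes}

\begin{thm}\label{t:complex}
There is a universal constant $C_0$ with the following property. If $Z$ is a simplicial 2-complex with $N$ simplices, piecewise linearly embedded in $M-K$ and not removable, then $d(K,F)\le C_0N$.
\end{thm}

The proof occupies this section. We may assume $d(K,F)\ge3$, so that $M-K$ is hyperbolic. In particular $\pi_2(M_K)=0$, the group $\pi_1(M_K)$ is torsion-free and non-abelian, and a meridian of $K$ has infinite order. Thus a closed path in an inessential graph which is null-homotopic in $M_K$ is null-homotopic in $F_K$. After attaching small flaps, we may assume that each vertex and edge of $Z$ lies in a triangle. Let $G$ be the 1-skeleton.

Isotope $Z$ in $M-K$ to a piecewise smooth position with these properties.
\begin{itemize}
\item $G$ misses $h^{-1}\{0,1\}$, and the triangles are transverse to this set.
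\item Elsewhere $h$ is Morse on each open edge and triangle. The critical points and vertices have distinct heights, which we call {\it critical values}.
\item The vertices lie below all critical points of edges.
\item The vertices and the critical points of edges are strict local extrema of $h|_Z$.
\end{itemize}
The last two are arranged by pulling the vertices down, and by turning the triangles upward near each vertex and each minimum of an edge, and downward near each maximum. Among such positions, minimize the number of critical points of edges. Subject to this, minimize the number of pairs consisting of a minimum and a higher maximum on edges.

For a regular value $t$, let $\tau_t=Z\cap F(t)$ and $\CC_t=\CC(\tau_t)$. The graph $\tau_t$ is made of {\it arcs} and {\it circles} lying in the triangles. An inessential graph misses a spine of $F_K$, so our hypothesis gives the following.
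\begin{itemize}
\item[$(*)$] If $g\colon Z\to M-K$ is homotopic to the inclusion, then $g(Z)\cap F(t)$ is not contained in an inessential graph.
\end{itemize}
In particular each $\tau_t$ is essential. A local extremum of $h|_Z$ only creates or destroys a component lying in a disk, so $\CC_t$ changes only at saddles.

Given finitely many regular levels, cut the triangles along the arcs (but not the circles) at those levels. The resulting disks are {\it regions}. The levels also cut $G$ into pieces, and those containing no vertex are {\it strings}. A region is a {\it rectangle} if it is bounded by two strings and two arcs. It is a {\it bigon} if it is bounded by one string and one arc. A bigon is {\it upper} or {\it lower} according as its string is above or below its arc.

\begin{clm}\label{c:thin}
Between two critical points of edges which are consecutive in height and of opposite types, there is a regular level with no bigons.
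\end{clm}

\begin{proof}
This is Gabai's argument \cite{Ga}. The interior of a bigon misses $G\cup K$, so its string can be isotoped across it. If the lower critical point is a maximum, any bigon lets us remove critical points or move a maximum below a minimum. So every level in between will do.

Suppose the lower critical point is a minimum. There is a lower bigon just above it, and an upper bigon just below the maximum. No level has both kinds. Indeed, two such bigons meet in at most a common corner, and so allow us to cancel critical points or to move a maximum below a minimum. If the claim fails, some saddle therefore destroys a lower bigon and creates an upper one. At the saddle these bigons become adjacent sectors of one triangle. Isotoping the edge across their union removes at least two critical points, a contradiction.
\end{proof}

Choose one such level for each such pair, together with one level below and one above all critical values. Call these the {\it normal levels} $a_0<\dots<a_m$. The $j$th {\it slab} is $h^{-1}[a_{j-1},a_j]$. In each slab the edges have no maxima or have no minima, so a segment of an edge in a slab has at most one critical point.

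At a normal level every arc joins different edges of its triangle. Hence the normal levels cut each triangle into rectangles and at most four other regions, which we call {\it special}. The boundary of a special region consists of at most three arcs and at most three segments of edges. We assign each region to the slab containing its boundary; its interior may leave that slab through circles. Let $w_j$ be the number of special regions of the $j$th slab. Then
\[\sum w_j\le4N.\]

\begin{dfn}
A regular level $t$ is {\it low} if $\dist(\CC_t,V)\le1$, and {\it high} if $\dist(\CC_t,V')\le1$. It is {\it clean} if it is neither.
\end{dfn}

\begin{clm}\label{c:loop}
Suppose $t$ is not low and $\sigma\subset\tau_t$ is connected and does not fill. A closed path in $\sigma$ which is null-homotopic in $H(t)$ is null-homotopic in $F_K$. The same holds for $H'(t)$ if $t$ is not high.
\end{clm}

\begin{proof}
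Otherwise apply the loop theorem to $N(\sigma)$ and the kernel of $\pi_1(N(\sigma))\to\pi_1(F_K)$. It gives a disk in $H(t)$ whose boundary lies in $N(\sigma)$ and is nontrivial in $F_K$. This boundary is not a meridian, so it belongs to $V$. It is disjoint from an essential component of $\partial N(\sigma)$, which belongs to $\CC_t$. So $t$ is low.
\end{proof}

If the circles in a disk of $Z$ at level $t$ are trivial in $F_K$, we may {\it cap} that disk: replace each maximal subdisk bounded by such a circle with the disk the circle bounds in $F(t)$. The result is homotopic to the original relative to its boundary, and lies on one side of $F(t)$. We can cap at two levels in the same way. By Claim \ref{c:loop}, applied to an innermost nontrivial circle, every circle at a clean level is trivial.

\begin{dfn}
Cut along some regular levels. Let $\Gamma$ be a connected graph whose vertices are strings and whose edges are rectangles joining them. A {\it block} $B$ is the union of these strings and rectangles, possibly with some bigons attached along the strings. The arcs of the bigons are {\it rungs}. Let $\partial B$ be the graph formed by the endpoints of the strings and the boundary arcs of the rectangles and bigons. Let $\partial^\circ B$ be the result of deleting the rungs.
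\end{dfn}

Without its bigons, $B$ is an $I$-bundle over $\Gamma$, and $\partial^\circ B$ double covers $\Gamma$. Either all strings join two different levels, and $B$ is a {\it through} block, or all have both ends on one level, and $B$ is a {\it turning} block. If the circles at the two levels are trivial, capping shows that the two ends of a through block are parallel.

\begin{clm}\label{c:turning}
Let $B$ be a turning block with ends at level $t$ and strings below $t$. Suppose all circles of $\tau_t$ are trivial. Then $\partial^\circ B$ does not fill. If moreover $t$ is not low, then $\partial B$ does not fill, and it is inessential whenever $\partial^\circ B$ is. The symmetric statements hold for blocks above $t$.
\end{clm}

\begin{proof}
Suppose $\partial^\circ B$ fills. If it has two components, then one surjects onto $\pi_1(M_K)$ and the other is inessential. This is impossible, since they are homotopic in $M_K$.

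So $\partial^\circ B$ is connected and the $I$-bundle is twisted. The disks in $F(t)$ bounded by circles miss $\partial^\circ B$. By innermost disk exchanges we may therefore properly embed the bundle in the handlebody $h^{-1}[0,t]$. Its regular neighborhood is a twisted $I$-bundle over a non-orientable surface, meeting $h^{-1}(t)$ in $N(\partial^\circ B)$. To each boundary circle of the zero section attach half of the vertical annulus, and then a disk of $h^{-1}(t)-N(\partial^\circ B)$. This gives a closed non-orientable surface embedded in a handlebody, which is impossible.

Now suppose $t$ is not low and $B$ has a rung. That rung, with the two lifts of a maximal tree of $\Gamma$, forms a maximal tree of $\partial B$. The remaining edges give a basis of $\pi_1(\partial B)$. The kernel of $\pi_1(\partial B)\to\pi_1(B)=\pi_1(\Gamma)$ is normally generated by the other rungs and by the elements $e'(e'')^{-1}$, where $e',e''$ are the lifts of an edge outside the tree. Each of these lies in a subgraph of rank at most two, and by capping is null-homotopic in $H(t)$. By Claim \ref{c:loop}, the map $\pi_1(\partial B)\to\pi_1(F_K)$ factors through $\pi_1(\Gamma)$.

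So the image of $\pi_1(\partial B)$ contains that of a component of $\partial^\circ B$ with index at most two. The latter has infinite index in $\pi_1(F_K)$, so $\partial B$ does not fill. If the latter is trivial or peripheral, so is the former.
\end{proof}

\begin{clm}\label{c:global}
Suppose the regular level $t$ is normal, or lies in a slab without maxima and is not low, or lies in a slab without minima and is not high. Then $\nu(\tau_t)\le24N$.
\end{clm}

\begin{proof}
A circle of $\tau_t$ is null-homotopic in $M_K$, so it is not peripheral. If it is essential, then $\tau_t$ does not fill. Assume then that all circles are trivial. By symmetry we consider only the first two cases.

Cut along $t$ and the normal levels. In a slab without maxima, the pieces below $t$ of any rectangle of the slab are rectangles or bigons. Starting on the lower side of an arc of $\tau_t$, follow the chain of adjacent rectangles until it returns to level $t$, ends in a bigon, or reaches a piece of a special region. Each special region has at most three boundary arcs and contains at most three arcs at level $t$. Chains can be retraced, so at most $24N$ arcs of $\tau_t$ lead to special regions. Delete them. What remains is a disjoint union of trivial circles, points, and graphs $\partial B$ for turning blocks $B$ below $t$. These blocks have no rungs if $t$ is normal. Apply Claim \ref{c:turning}.
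\end{proof}

The next two claims supply the two hypotheses of Lemma \ref{l:chain}.

\begin{clm}\label{c:normal}
Suppose $i<l$, all regular levels in $[a_i,a_l]$ are clean, and $\CC_{a_i}\cap\CC_{a_l}=\emptyset$. Let $W=w_{i+1}+\dots+w_l$. Then $W\ge1$, and $\nu(\tau_{a_j})\le3W$ for $i\le j\le l$.
\end{clm}

\begin{proof}
If $j<l$, follow the chain of rectangles on the upper side of each arc of $\tau_{a_j}$ until it reaches level $a_j$, level $a_l$, or a special region. If $j>i$, do the same on the lower side, with $a_i$ in place of $a_l$. Delete the arcs which lead to special regions. There are at most $3W$ of them.

Suppose a component $\sigma$ of the remainder fills. If $j<l$, it lies in an end of a block above $a_j$, for the cut along $a_j$ and $a_l$. By Claim \ref{c:turning} this is a through block. So in all cases $\sigma$ is parallel to a subgraph of $\tau_{a_l}$, and likewise to a subgraph of $\tau_{a_i}$. Then $\CC(\sigma)\subset\CC_{a_i}\cap\CC_{a_l}$, a contradiction.

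Now suppose $W=0$, and cut only along $a_i$ and $a_l$. The part of $Z$ between these levels is a disjoint union of blocks, attached to the rest of $Z$ only along their ends. Cap each turning block and project it vertically into the level containing its ends. The resulting map of $Z$ meets an intermediate regular level only in trivial circles and in through blocks. The through blocks have inessential ends, since $\CC_{a_i}\cap\CC_{a_l}=\emptyset$. By capping, they meet the intermediate level in inessential graphs as well. This contradicts $(*)$.
\end{proof}

\begin{clm}\label{c:slab}
Suppose $s<t$ are regular levels in the $j$th slab, and all regular levels in $[s,t]$ are clean. Then $\dist(\CC_s,\CC_t)=O(w_j+1)$.
\end{clm}

\begin{proof}
Write $w=w_j$. We treat a slab without maxima; for the other case reverse $h$. We may assume $s>a_{j-1}$. There are three steps.

\medskip
\noindent{\it Step 1: Reduction to inessential blocks.} For regular $u\in[s,t]$, obtain $U_u$ from $\tau_u$ by deleting the circles and the arcs lying in special regions. At most $3w$ arcs are deleted. The pieces below $u$ of the rectangles of the slab form maximal blocks, and $U_u$ consists of their ends at level $u$ and isolated points. Let $U^\circ_u$ be $U_u$ without its rungs. By Claim \ref{c:turning}, $U_u$ is essential if and only if $U_u^\circ$ is.

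Each edge of $U^\circ_u$ is joined to the top of the slab by a rectangle with monotone strings. So for $u<u'\le t$ the graph $U^\circ_u$ is parallel, apart from isolated points, to a subgraph of $U^\circ_{u'}$. Thus once $U_u$ is essential it remains so, and $\CC_u$ meets $\CC_t$.

If $U_s$ is essential, we are done. If $U_t$ is essential and $U_s$ is not, choose regular levels $s<t'<t''\le t$, with one critical value between $t'$ and $t''$, such that $U_{t'}$ is inessential and $U_{t''}$ is essential. Then $\nu(\tau_{t'})\le3w$. By Lemma \ref{l:saddle}, every element of $\CC_{t'}$ is within $O(w+1)$ of $\CC_t$. Replacing $t$ by $t'$, we may assume that every $U_u$ is inessential.

\medskip
\noindent{\it Step 2: Pruning the blocks.} Consider the blocks of Step 1 for $u=t$, with the through blocks cut off below at level $s$. Call a string {\it marked} if it lies on the boundary of a special region. At most $3w$ strings are marked. Each block $B$ is attached to the rest of $Z$ only along $\partial B$ and its marked strings, and $\partial B$ is inessential at each of its levels.

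Let $B$ be a block over $\Gamma$ with $k\ge1$ marked strings. Define
\[\theta\colon\pi_1(\Gamma)\to\pi_1(M_K)\times\ZZ/2,\]
where the first coordinate is induced by inclusion and the second records the twisting of the bundle. The untwisted loops come from a component of $\partial^\circ B$. Their image $J$ is therefore trivial or generated by a meridian, and it has index at most two in the image of $\theta$.

If $J$ is nontrivial, some embedded cycle $c\subset\Gamma$ is nontrivial in $M_K$. It is covered by a nontrivial simple loop of $\partial^\circ B$, which must be peripheral and so generates $J$. Hence $\theta(c)$ generates a subgroup of index at most two in the image of $\theta$. In all cases, adding at most two edges to a suitable maximal tree gives a subgraph $\Gamma_1\subset\Gamma$ with the same image under $\theta$. Let $B_1$ be the bundle over $\Gamma_1$, together with one bigon of $B$ if there are any.

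Form a space $E$ by abstractly attaching $B_1$ to $F(s)\sqcup F(t)$ along $\partial B_1$. We check that the boundary of each rectangle or bigon of $B$ omitted from $B_1$ is null-homotopic in $E$.
\begin{itemize}
\item For a rectangle over an edge $e$, choose a path $p$ in $\Gamma_1$ with the same endpoints and $\theta(ep^{-1})=1$. The two lifts of $ep^{-1}$ are closed paths in $\partial B$ which are null-homotopic in $M_K$, and hence in their level surfaces. So the boundary of the rectangle is homotopic in $E$ to the boundary of the band over $p$.
\item For a bigon, join its string to that of the retained bigon by a path in $\Gamma_1$. The two bigons and the band over this path form a singular disk with boundary in $\partial B$. That boundary is null-homotopic in $F(t)$, and the assertion follows.
\end{itemize}
So the natural map $B_1\cup\partial B\to E$ extends over $B$. Since $\pi_2(M_K)=0$, the composition $B\to E\to M-K$ is homotopic to the inclusion relative to $B_1\cup\partial B$.

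Next, repeatedly delete from $\Gamma_1$ any vertex of valence one, with its edge, unless it is marked or carries the retained bigon. Each deletion is a collapse of $E$. Let $B'$ be the remaining block. We have homotoped $B$ into $B'\cup F(s)\cup F(t)$, keeping $\partial B$ and the marked strings fixed. The graph of $B'$ has rank at most two and at most $k+1$ leaves. Cut it at the marked vertices, the vertex carrying the bigon, and the vertices of valence at least three. This divides it into $O(k)$ paths. We call the union of the rectangles over such a path a {\it strip}.

Let $Y$ be the union of the special regions of the slab and all the blocks $B'$. For regular $u\in(s,t)$ put $\sigma_u=Y\cap F(u)\subset\tau_u$. Our homotopies extend by the identity over $Z$. Afterwards $Z$ meets $F(u)$ only in $\sigma_u$, in trivial circles, and in the components of $U_u$ belonging to blocks with no marked string. By $(*)$, the graph $\sigma_u$ is essential.

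\medskip
\noindent{\it Step 3: Counting.} The complex $Y$ is a union of $O(w)$ polygons, namely special regions, strips and bigons. Each has at most six sides on which $h$ is monotone. Its other sides are level, at heights outside $(s,t)$. A polygon meets $F(u)$ in proper arcs and closed curves. The closed curves are components of $\sigma_u$. They are trivial in $F_K$, since each is a circle or lies in $U_u$, and is null-homotopic in $M_K$.

The {\it type} of a proper arc consists of its polygon and the two monotone sides it joins. There are $O(w)$ types, and each occurs at most once at a given level. Two arcs of the same type cobound a quadrilateral with monotone sides, which contains an arc of that type at every regular level in between. So each type occurs over an interval of levels. Capping these quadrilaterals shows that the subgraphs formed at two levels by the same set of types are parallel.

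Choose levels $u_0<\dots<u_p$, one in each interval of regular values in $(s,t)$. Let $v_i$ be the number of types occurring at exactly one of $u_{i-1}$ and $u_i$. Then $\sum v_i=O(w)$. Suppose $\CC(\sigma_{u_i})\cap\CC(\sigma_{u_l})=\emptyset$ with $i<l$, and set $W=v_{i+1}+\dots+v_l$. At each of $u_i,\dots,u_l$, the types occurring throughout $[u_i,u_l]$ form an inessential subgraph, and at most $W$ other types occur. Hence $W\ge1$, and $\nu(\sigma_{u_q})\le W$ for $i\le q\le l$.

Lemma \ref{l:diam} now gives the first hypothesis of Lemma \ref{l:chain}. Lemma \ref{l:saddle}, with the case $l=i+1$, gives the second. So $\CC(\sigma_{u_0})\subset\CC_s$ and $\CC(\sigma_{u_p})\subset\CC_t$ are within $O(w)$ of each other.
\end{proof}

We can now finish the proof of Theorem \ref{t:complex}. The critical values divide $(0,1)$ into intervals on which $\CC_t$ is constant. For $t$ near zero, $\tau_t$ is an essential union of circles bounding disks in $H(t)$. So the first interval is low, and similarly the last is high.

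If a normal level is both low and high, then $d(K,F)=O(N)$ by Claim \ref{c:global} and Lemma \ref{l:diam}. Assume this does not happen. Label an interval $-$ if it is low but not high, and $+$ if it is high but not low. An interval which is both lies in a single slab. Label it $-$ if that slab has no maxima, and $+$ otherwise. The first label is $-$ and the last is $+$. Choose an interval labelled $-$ and a later one labelled $+$ with only clean intervals between them.

Suppose these two intervals are adjacent, and consider the slab containing their common endpoint. If it has no maxima, Claim \ref{c:global} applies to the interval labelled $+$. Otherwise it applies to the interval labelled $-$. In either case Lemma \ref{l:saddle} gives $d(K,F)=O(N)$.

If they are not adjacent, choose $s<t$ in the first and last of the clean intervals between them. By Claim \ref{c:global} and Lemmas \ref{l:diam} and \ref{l:saddle}, the set $\CC_u$ has diameter $O(N)$ for all regular $u\in[s,t]$, and both $\dist(V,\CC_s)$ and $\dist(\CC_t,V')$ are $O(N)$. It remains to bound $\dist(\CC_s,\CC_t)$.

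If $(s,t)$ contains no normal level, Claim \ref{c:slab} does this. Otherwise let $a_p,\dots,a_q$ be the normal levels it contains. Claim \ref{c:slab} bounds $\dist(\CC_s,\CC_{a_p})$ and $\dist(\CC_{a_q},\CC_t)$ by $O(N)$. Now apply Lemma \ref{l:chain} to $\CC_{a_p},\dots,\CC_{a_q}$ with the weights $w_j$. The first hypothesis follows from Claim \ref{c:normal} and Lemma \ref{l:diam}. The second follows from Claim \ref{c:slab} when $w_j\ge1$, and from Claim \ref{c:normal} when $w_j=0$. Therefore
\[\dist(\CC_{a_p},\CC_{a_q})=O\Big(\sum w_j\Big)=O(N).\]
Adding these estimates gives $d(K,F)=O(N)$. \qed

\section{Proof of Main Theorem}

\begin{thm}\label{t:main}
There is a universal constant $C\ge2$ with the following property. Let $K$ be a knot, or the empty set, in bridge position with respect to a Heegaard surface $F$ of a closed, orientable 3-manifold $M$. Let $S$ be a compact, connected surface with $\chi(S)<0$, and let $f\colon (S,\partial S)\to (M_K,\partial M_K)$ be any $\pi_1$-injective map. Then $d(K,F)\le C|\chi(S)|$.
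\end{thm}

We may assume $d(K,F)\ge3$, so that $M-K$ is hyperbolic. Triangulate its thick part $X$ as in Lemma \ref{l:mesh}.

\begin{clm}\label{c:factor}
Let $Y$ be the union of $n\ge1$ tetrahedra of $X$ and all thin pieces meeting them, and suppose $Y$ is connected. Then either $d(K,F)=O(n)$, or $\pi_1(Y)\to\pi_1(M_K)$ factors, up to conjugacy, through $\Lambda_P\to\pi_1(M_K)$ for some spine $P$.
\end{clm}

\begin{proof}
Let $Z$ be the union of the boundaries of these tetrahedra and the boundary tori of these thin pieces. The tori may contain far more than $n$ triangles. However, they meet the chosen tetrahedra in a subcomplex with $O(n)$ simplices. The complementary surfaces in the tori have $O(n)$ boundary edges, and $O(n)$ total genus. Retriangulating them gives $Z$ a simplicial structure with $O(n)$ simplices. If $Z$ is not removable, Theorem \ref{t:complex} gives the first conclusion.

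Otherwise $\pi_1(Z)\to\pi_1(M_K)$ factors through some $\Lambda_P$. The space $Y$ is obtained from $Z$ by attaching balls, tubes and cusps. So it suffices to show that the meridian of each tube dies in $\Lambda_P$. Let $A\subset\Lambda_P$ be the image of the group of its boundary torus. Then $A$ is abelian and maps onto an infinite cyclic loxodromic group. So $A$ is not conjugate into the peripheral factor. By Lemma \ref{l:freeproduct} and the Kurosh subgroup theorem, $A$ is infinite cyclic. Hence $A$ injects into $\pi_1(M_K)$, and the meridian is trivial in $A$.
\end{proof}

After passing to a double cover, which doubles $C$, we may assume $S$ is orientable. We use Thurston's pleated surfaces \cite[Chapter 8]{Thu}, \cite{CEG} in the following form. Since $f$ is $\pi_1$-injective and takes boundary loops to parabolics, the interior of $S$ has a complete hyperbolic metric of area $2\pi|\chi(S)|$ for which $f$ is homotopic to a 1-Lipschitz map $g$ into $M-K$ taking cusps out the cusp.

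At each point of $g^{-1}(X)$ the injectivity radius of $S$ is at least $\epsilon$, because $g$ is 1-Lipschitz and $\pi_1$-injective. Comparing areas, a maximal $\epsilon$-separated subset of $g^{-1}(X)$ has at most $8|\chi(S)|/\epsilon^2$ points. The $\epsilon$-balls about their images cover $g(S)\cap X$. By Lemma \ref{l:mesh}, $g(S)$ meets $O(|\chi(S)|)$ tetrahedra.

Let $Y$ be the union of these tetrahedra and the thin pieces meeting them. Since $\pi_1(S)$ is not abelian, $g(S)$ does not lie in a thin piece. So $Y$ is connected and contains $g(S)$. It remains to exclude the second conclusion of Claim \ref{c:factor}.

That conclusion would give an injection $\pi_1(S)\to\pi_1(Y)\to\Lambda_P$. If $\partial S\neq\emptyset$, then $Y$ contains the cusp. The cusp group $\ZZ^2$ injects into $\Lambda_P$, and so is conjugate into the peripheral factor. The same is then true of each boundary loop of $S$.

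Represent $\Lambda_P$ by a wedge of circles and, if $K\neq\emptyset$, a torus. Realize the injection by a map of $S$ which sends $\partial S$ into the torus and is transverse to the midpoints of the circles. The preimages of the midpoints are simple loops. By injectivity they bound disks in $S$, so they can be removed by a homotopy. Then $\pi_1(S)$ injects into an abelian group, contradicting $\chi(S)<0$. \qed

\section{Applications}

In the first two corollaries, $C$ is the constant of Theorem \ref{t:main}.

\begin{cor}\label{c:covers}
If $\pi_1(M_K)$ contains the group of a closed, orientable surface of genus $g\ge2$, then $d(K,F)\le C(2g-2)$. If $S$ is a connected, two-sided, properly embedded incompressible surface with $\chi(S)<0$ in any finite cover of $M_K$, then $d(K,F)\le C|\chi(S)|$.
\end{cor}

\begin{proof}
A homomorphism from a surface group to $\pi_1(M_K)$ is induced by a map of the surface. An incompressible two-sided surface is $\pi_1$-injective, and remains so after composing with a covering map. Apply Theorem \ref{t:main} in both cases.
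\end{proof}

The second bound does not depend on the degree of the cover.

\begin{cor}\label{c:free}
If $d(K,F)\ge 2Cr$, then every subgroup of $\pi_1(M_K)$ of infinite index and rank at most $r$ is a free product of abelian groups. If $K$ is empty, every such subgroup is free.
\end{cor}

\begin{proof}
We may assume $r\ge1$, so $M-K$ is hyperbolic. If the first statement fails, Grushko's theorem gives a non-abelian, freely indecomposable subgroup of infinite index and rank at most $r$. The corresponding cover has an irreducible compact core \cite{Sc}, whose boundary is incompressible. If the boundary were empty or a union of tori, the cover would have finite volume. So some boundary component has genus $g\ge2$. Now $g$ is at most the first Betti number of the core, which is at most $r$. Corollary \ref{c:covers} gives $d(K,F)\le C(2r-2)$, a contradiction. When $K$ is empty, every nontrivial abelian subgroup is infinite cyclic.
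\end{proof}

\begin{cor}\label{c:volume}
There is a universal constant $C_1$ such that $d(K,F)\le C_1\vol(M_K)$ whenever $d(K,F)\ge3$.
\end{cor}

\begin{proof}
The thick part is covered by $O(\vol(M_K))$ balls of radius $\epsilon$ centered in it, so it has $O(\vol(M_K))$ tetrahedra. Apply Claim \ref{c:factor} with $Y=M-K$. Its second conclusion would embed $\pi_1(M_K)$ in a free product of abelian groups. This contradicts the Kurosh subgroup theorem, as $\pi_1(M_K)$ is freely indecomposable and non-abelian.
\end{proof}

\end{document}
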